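\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cQ}{{\mathcal Q}}

\title{Sharp Hessian damping for every real analytic phase in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider an oscillatory integral in two variables with an arbitrary real analytic phase, cut off to the set where the Hessian determinant has size $\epsilon$. We show that the best constant in the $\lambda^{-1}$ decay estimate, uniformly over linear perturbations of the phase, is comparable to $\epsilon^{-\theta}\log^s(1/\epsilon)$ for an explicit rational $\theta\in[\frac12,1]$ and an explicit $s\in\{0,1\}$. The phases with $\theta=\frac12$ are characterized by a Newton polygon condition weaker than Var\v{c}enko's. This removes the Whitney fold hypothesis from a theorem of Gressman. We also find, for each phase and including the endpoint, all powers of the Hessian determinant which restore the decay $\lambda^{-1}$.
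\end{abstract}

Phong, Stein, and Sturm \cite{pss} showed that an oscillatory integral operator on the line with polynomial phase has norm $O((\lambda\epsilon)^{-1/2})$ once its kernel is cut off to the set where the mixed second derivative of the phase has size $\epsilon$. Gressman \cite{gressman} proposed a translation-invariant counterpart in two dimensions. For a real phase $\Phi$ of $z=(x,y)\in\R^2$, write $H:=\det\operatorname{Hess}\Phi$ and
\[ I_\epsilon(\lambda,\xi):=\int e^{i\lambda(\Phi(z)+\xi\cdot z)}\chi(\epsilon^{-1}H(z))\psi(z)\,dz, \]
where $\chi\in C_c^\infty(\R\setminus\{0\})$ and $\psi$ is smooth and supported near the origin. The question is whether
\begin{equation}\label{question}
\sup_{\xi\in\R^2}|I_\epsilon(\lambda,\xi)|\le C\lambda^{-1}\epsilon^{-1/2}.
\end{equation}
Gressman proved \eqref{question} for analytic phases whose edge polynomials have gradient maps with at worst Whitney folds, with an extra factor $\log(1/\epsilon)$ when the Newton polygon has a vertex on the diagonal. He noted that \eqref{question} fails for $(y+x^2)^2$, and suggested that a hypothesis stronger than Var\v{c}enko's nondegeneracy condition \cite{varchenko} is needed. We will see that Var\v{c}enko's condition is enough, and we will find the sharp form of \eqref{question} for every analytic phase.

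A companion problem, going back to Sogge and Stein \cite{ss}, is to decide for which $\sigma\geq 0$ one has
\begin{equation}\label{damped}
\sup_{\xi\in\R^2}\left|\int e^{i\lambda(\Phi(z)+\xi\cdot z)}|H(z)|^\sigma\psi(z)\,dz\right|\le C\lambda^{-1}.
\end{equation}
Damped estimates have been studied for convex phases \cite{cdmm}, for homogeneous and mixed homogeneous phases \cite{ckz,ikm}, and for a particular class of analytic surfaces \cite{im}. Lee and Oh \cite{lo} proved \eqref{damped} with $\sigma=\frac12$ for convex analytic phases of finite type, along with results in three and four variables. Greenblatt \cite{greenblatt} treats general analytic phases and weights, with decay exponents up to $\frac13$.

Throughout, $\Phi$ is real analytic near the origin, $\Phi(0)=0$, and $\nabla\Phi(0)=0$. We assume $H(0)=0$ and $H\not\equiv0$, since both problems are trivial otherwise. Let $K=\sum c_{jk}x^ju^k$ be a convergent series, in which $k$ runs over nonnegative integers and $j$ over rationals which are bounded below and have a common denominator. For $a>0$, let $v_a(K)$ be the least value of $j+ak$ with $c_{jk}\neq0$. The sum of the terms attaining it is the \emph{$a$-principal part} of $K$. The principal parts of $\Phi(x,y)$ which are monomials correspond to the vertices of its Newton polygon, and the others are its \emph{edge polynomials}. The relevant nondegeneracy condition is the following.
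\begin{itemize}
\item[(N)] In every system of linear coordinates, no edge polynomial of $\Phi$ with $a\ne1$ has a critical point in $(\R\setminus\{0\})^2$.
\end{itemize}

The failure of (N) is measured along curves. A \emph{horn} consists of a system of linear coordinates, a real convergent Puiseux series $\rho(x)=cx^m+\cdots$ with $c\ne0$ and $m>1$, and a real number $a>m$. It represents the region $x>0$, $|y-\rho(x)|\lesssim x^a$, and on it we expand all functions in $x$ and $u:=y-\rho(x)$. The horn is \emph{degenerate} if the $a$-principal part of $\Phi$ has degree at least two in $u$. Define
\begin{equation}\label{theta}
\theta:=\frac12+\sup_{\text{degenerate horns}}\frac{a-m}{2\,(2v_a(\Phi)-3a+m-2)},
\end{equation}
an empty supremum being zero. Put $s:=1$ if $\theta=\frac12$ and, in some linear coordinates, the Newton polygon of $\Phi$ has a vertex on the diagonal. Put $s:=0$ otherwise.

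\begin{theorem}\label{main}
There is a neighborhood $U$ of the origin such that, for all $\psi\in C_c^\infty(U)$ and $\chi\in C_c^\infty(\R\setminus\{0\})$,
\begin{equation}\label{mainest}
\sup_{\lambda>0,\ \xi\in\R^2}\lambda|I_\epsilon(\lambda,\xi)|\le C\epsilon^{-\theta}\log^s\frac1\epsilon,\qquad 0<\epsilon<\tfrac12.
\end{equation}
If $\psi,\chi\ge0$, $\psi(0)>0$, and $\chi$ vanishes identically on neither half-line, then the reverse inequality holds, with another positive constant, for all small $\epsilon$. The number $\theta$ is rational, lies in $[\frac12,1]$, and equals $\frac12$ if and only if \textup{(N)} holds.
\end{theorem}

\begin{theorem}\label{second}
Let $\sigma\geq0$. The estimate \eqref{damped} holds for every $\psi\in C_c^\infty(U)$ if and only if $\sigma\ge\theta$, with one exception. If $\theta=\frac12$ and, in some linear coordinates, the Newton polygon has a vertex whose coordinates are both positive and even, then it holds if and only if $\sigma>\frac12$.
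\end{theorem}

Only finitely many coordinate systems need to be inspected in (N) and in the conditions on vertices. Indeed, if an $a$-principal part with $a>1$ has degree at least two in $y$, then $y^2$ divides the lowest homogeneous part of $\Phi$, and such principal parts are unchanged by $x\mapsto x+cy$. So one system for each repeated real linear factor suffices. Var\v{c}enko's condition asks that, in the given coordinates, no edge polynomial have a critical point off the axes. It forces the repeated real factors to be among $x$ and $y$, and hence implies (N). Gressman's hypothesis implies Var\v{c}enko's, since a fold cannot collapse a curve to a point, but it excludes such phases as $x^4+y^4$. Thus Theorem \ref{main} contains his theorem and shows that its logarithm is necessary. Convex phases satisfy (N) and have no vertices off the axes, so Theorem \ref{second} contains the case of \eqref{damped} due to Lee and Oh.

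The supremum \eqref{theta} likewise reduces to finitely many curves (Section \ref{lowersec}). For example, $\theta=1$ for $(y+x^2)^2$, and $\theta=1-\frac2n$ for $(y+cx^2)^2+x^n$ when $c\neq0$ and $n\ge5$. The last example shows that analyticity cannot be dropped. A flat perturbation of $y^2+x^5$ can be made to agree, up to affine terms, with $(y-2^{-\nu}+c_\nu x^2)^2+x^5$ near each point $(0,2^{-\nu})$, where $c_\nu\ne0$ decreases rapidly. Its Taylor series satisfies (N), but \eqref{question} fails by a power of $\epsilon$ in every neighborhood of the origin.

The argument has two parts. Section \ref{boxsec} estimates oscillatory integrals on boxes which follow a curve, and isolates the loss caused by the bending of the box. Section \ref{proofsec} builds such boxes from Puiseux roots, in the manner of Phong and Stein \cite{ps}, and sums the estimates. The division into vertex and edge estimates, and the use of nonstationary boxes to remove logarithms, follow \cite{gressman}. A third derivative test along curves like the one below appears in \cite{greenblatt}.

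\section{Oscillatory Integrals on Curved Boxes}\label{boxsec}

Let $\Omega$ be a fixed compact rectangle. We write $g=O_\infty(N)$ if $g$ and each of its derivatives are $O(N)$ on $\Omega$. A \emph{normalized amplitude} is a function $\alpha=O_\infty(1)$ supported in a fixed compact subset of the interior of $\Omega$. Fix a smooth even function $\varphi$, nonincreasing on $[0,\infty)$, equal to one on $[-1,1]$ and supported in $[-2,2]$. Put
\[ \eta(\tau):=\varphi(\tau)-\varphi(2\tau),\qquad \omega(\tau):=\min\{\tau,\tau^{-1}\}^{1/6}. \]
The sum of $\omega$ over any sequence which grows at least geometrically is $O(1)$. We use van der Corput's lemma and stationary phase with parameters freely; see \cite[Chapter VIII]{stein}.

\subsection{The effect of bending}

Consider a smooth real phase on $\Omega$ of the form
\[ f(x,u)=h(x)+p(x)u+G(x,u). \]
Given a real function $\kappa(x)$, set
\[ Q:=f_{xx}-\kappa f_u,\qquad \cD:=Qf_{uu}-f_{xu}^2. \]
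If $u=y-\rho(x)$ and $\kappa=\rho''$, then $\cD$ is the Hessian determinant of $f$ in the variables $(x,y)$. We assume that, for some $B_1,R\ge0$ and $B_2>0$,
\begin{equation}\label{hyp}
G=O_\infty(B_2),\quad p'=O_\infty(B_1),\quad |p'|\approx B_1,\quad \kappa=O_\infty(R),
\end{equation}
and we put $B:=\max\{B_1,B_2\}$.

\begin{lemma}\label{boxlem}
Let $\alpha$ be a normalized amplitude. In addition to \eqref{hyp}, suppose that $\cD=O_\infty(\Delta)$, that $|f_{uu}|\approx B_2$ and $|\cD|\approx\Delta>0$ on the support of $\alpha$, and that for some $B_0\geq0$
\begin{equation}\label{third}
\Big|\int_Je^{i\lambda h}dx\Big|\lesssim(\lambda B_0)^{-1/3}
\end{equation}
for all subintervals $J$. Then
\[ \lambda\Delta^{1/2}\Big|\int e^{i\lambda f}\alpha\Big|\lesssim\Pi+\mathbf 1_{B_1>B_2}\,\omega(\Delta/B_1^2)+(1+\Lambda)\big(\omega(\lambda B_2)+\omega(\lambda B)\big), \]
where $\Pi=1$ and
\[ \Lambda:=R^{1/2}\min\{(B_2/B)^{1/2},(B_2/B_0)^{1/3}\}. \]
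One may take $\Pi=0$ if $|f_u|\gtrsim B_2$ on the support of $\alpha$. One may take $\Pi=\omega(\lambda\Delta B_2/B^2)$ if $f$ has no critical point in $\Omega$ at which $|\cD|\approx\Delta$.
\end{lemma}

\begin{proof}
By a partition of unity, assume that $\alpha$ is supported in a small square, and that $|f_{uu}|\approx B_2$ and $|\cD|\approx\Delta$ on its concentric triple $X\times Y\subset\Omega$. For $V\ge B_2$ put $L_V:=\min\{1,V/B\}$. The set $X_V:=\{x\in X:|p(x)|\le2V\}$ is an interval of length $O(L_V)$. On $X_V\times Y$, the function $(f-h)/V$ has bounded derivatives in the variables $(x/L_V,u)$. Split $\alpha=\alpha_0+\alpha_1$, where $\alpha_0:=\alpha\,\varphi(f_u/(cB_2))$ and $c$ is small.

We first show that $\alpha_0$ contributes $O(\Pi)$. If $|f_u|\gtrsim B_2$ on the support of $\alpha$, then $\alpha_0=0$. In general $|p|\lesssim B_2$ on the support of $\alpha_0$, so its projection to the $x$-axis is covered by $O(1)$ disjoint intervals of length $cL$, where $L:=B_2/B$. Let $J$ be one which meets the projection. Since $f_{xu}=O(B)$ and $|f_{uu}|\approx B_2$, the equation $f_u=0$ has a unique solution $u_c(x)$ well inside $Y$ for every $x$ in the double $2J$. The function $g(x):=f(x,u_c(x))$ satisfies $g''=\cD/f_{uu}$, because the term involving $\kappa$ vanishes when $f_u=0$. Hence $|g''|\approx\Delta/B_2$ on $2J$. Stationary phase in $u$ gives
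\[ \int e^{i\lambda f}\alpha_0\,du=e^{i\lambda g(x)}\beta(x),\qquad|\beta|+L|\beta'|\lesssim(\lambda B_2)^{-1/2}\quad\text{on }J. \]
By the second derivative test, the integral of this over $J$ is $O(\lambda^{-1}\Delta^{-1/2})$. If $f$ has no critical point in $X\times Y$, then $g'$ has no zero in $2J$, so $|g'|\gtrsim L\Delta/B_2$ on $J$. The trivial estimate and the first derivative test then improve the bound by the factor $\min\{\mu,\mu^{-1}\}^{1/2}$, where $\mu=\lambda L^2\Delta/B_2=\lambda\Delta B_2/B^2$.

Next, decompose $\alpha_1$ by the cutoffs $\varphi(p/V)$ for $V=B_2$ and $\eta(p/V)$ for $V=2B_2,4B_2,\ldots$. The piece $\alpha_V$ has bounded derivatives in $(x/L_V,u)$, and $|f_u|\approx V$ on its support. Integration by parts in $u$ gives
\begin{equation}\label{parts}
\int e^{i\lambda f}\alpha_V\,du=e^{i\lambda h(x)}\beta_V(x),\qquad|\beta_V|+L_V|\beta_V'|\lesssim(1+\lambda V)^{-2}.
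\end{equation}
So its contribution is at most a constant times
\[ E_V:=\lambda\Delta^{1/2}(1+\lambda V)^{-2}\sup_{J\subset X_V}\Big|\int_Je^{i\lambda h}dx\Big|. \]
On $X_V\times Y$ we have $\cD=h''f_{uu}+O(B^2+RVB_2)$. Each $V$ therefore falls under one of three cases.

If $\Delta\gg B^2+RVB_2$, then $|h''|\approx\Delta/B_2$ on $X_V$. Thus $E_V\lesssim(\lambda B_2)^{1/2}(1+\lambda V)^{-2}$, and these terms sum to $O(\omega(\lambda B_2))$.

If $\Delta\lesssim B^2$, bound the integral over $J$ by $O(L_V)$. When $B_1>B_2$ this gives $E_V\lesssim\Delta^{1/2}B_1^{-1}\lambda V(1+\lambda V)^{-2}$, with sum $O(\omega(\Delta/B_1^2))$. Otherwise it gives $E_V\lesssim\lambda B_2(1+\lambda V)^{-2}$, with sum $O(\omega(\lambda B_2))$.

If $\Delta\lesssim RVB_2$, the bound $O(L_V)$ and the bound \eqref{third} give, respectively,
\begin{align*}
E_V&\lesssim R^{1/2}(B_2/B)^{1/2}\min\{V/B,B/V\}^{1/2}\,\lambda V(1+\lambda V)^{-2},\\
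E_V&\lesssim R^{1/2}(B_2/B_0)^{1/3}(\lambda B_2)^{1/6}(\lambda V)^{1/2}(1+\lambda V)^{-2}.
\end{align*}
The first sums to $O(R^{1/2}(B_2/B)^{1/2}\omega(\lambda B))$, and the second sums to $O(R^{1/2}(B_2/B_0)^{1/3}\omega(\lambda B_2))$. We use the one corresponding to the minimum in $\Lambda$.
\end{proof}

When the mixed derivative dominates, no lower bound on $f_{uu}$ is needed.

\begin{lemma}\label{saddlelem}
Assume \eqref{hyp} and
\[ B_2\le\delta B_1,\qquad RB_2^2\le\delta B_1^2,\qquad Q=O_\infty(\delta B_1^2/B_2), \]
where $\delta$ is small in terms of the implicit constants in these hypotheses. Then $\lambda B_1|\int e^{i\lambda f}\alpha|\lesssim1$ for every normalized amplitude $\alpha$.
\end{lemma}

\begin{proof}
The pieces $\alpha\,\eta(p/V)$ with $V\gg B_2$ satisfy \eqref{parts}, and contribute $\lesssim\sum_V\lambda V(1+\lambda V)^{-2}\lesssim1$. On the remaining piece $|p|\lesssim B_2$, so $x$ lies in an interval of length $O(L)$, where $L=B_2/B_1$. In the variables $(x/L,u)$, the second derivatives of $f/B_2$ are
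\[ L^2(Q+\kappa f_u)/B_2,\qquad(p'+G_{xu})/B_1,\qquad G_{uu}/B_2. \]
They have sizes $O(\delta)$, $\approx1$, and $O(1)$, and all their derivatives are bounded. The Hessian determinant thus has size $\approx1$, and stationary phase bounds the integral by $O(L/(\lambda B_2))=O(1/(\lambda B_1))$.
\end{proof}

\subsection{Nonstationary phase with a singular weight}

Call $W$ an \emph{admissible weight} if $W(0)=0$ and $|W^{(k)}(\tau)|\lesssim_k|\tau|^{1/2-k}$ for $\tau\ne0$ and $k\ge0$. These bounds are invariant under $W\mapsto N^{-1}W(N^2\,\cdot)$. The two weights of interest are $\epsilon^{1/2}\chi(\tau/\epsilon)$ and $|\tau|^{1/2}$.

\begin{lemma}\label{roughlem}
Let $\alpha$ be normalized and $W$ admissible. Let $f,K$ be real, with $\nabla f,K=O_\infty(1)$ and $|\nabla f|\gtrsim1$ on the support of $\alpha$. Suppose that on each line parallel to an axis, each level set of $K$ has $O(1)$ components. Then $|\int e^{i\lambda f}W(K)\alpha|\lesssim(1+\lambda)^{-3/2}$.
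\end{lemma}

\begin{proof}
The last hypothesis gives $\int_{|K|\le2\delta}|\nabla K|\lesssim\delta$. For dyadic $\delta\lesssim1$, it follows that $W(K)\eta(K/\delta)\alpha$ and its first derivatives have $L^1$ norm $O(\delta^{1/2})$, while its second derivatives have $L^1$ norm $O(\delta^{-1/2})$. For $\lambda\geq1$, integrate by parts once if $\delta\le\lambda^{-1}$ and twice otherwise, and sum over $\delta$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{second}}\label{proofsec}

We begin with the algebra of horns. For a real Puiseux series $\rho$, put $F(x,u):=\Phi(x,\rho(x)+u)$. The chain rule gives
\begin{equation}\label{identity}
H=\cQ S-P^2,\qquad \cQ:=F_{xx}-\rho''F_u,\quad P:=F_{xu},\quad S:=F_{uu}=\Phi_{yy}.
\end{equation}
On a degenerate horn, $v_a(\rho''F_uF_{uu})=2v_a(\Phi)-3a+m-2$. The other terms of $H$ have $v_a\geq 2v_a(\Phi)-2a-2$, which is larger. Hence
\begin{equation}\label{value}
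v_a(H)=2v_a(\Phi)-3a+m-2,\qquad\frac12+\frac{a-m}{2v_a(H)}=\frac{v_a(\Phi)-1-a}{v_a(H)}.
\end{equation}
Since $v_a(\Phi)\ge2a$, we have $v_a(H)>a-m$, and so $\theta\le1$.

If $\rho=cx^m+\cdots$ with $c\neq0$ and $m>0$, and $\phi$ is the $m$-principal part of $\Phi(x,y)$, then the $m$-principal part of $F$ is $\phi(x,cx^m+u)$. By Euler's identity,
\begin{equation}\label{euler}
u^2\text{ divides }\phi(x,cx^m+u)\iff\nabla\phi(1,c)=0,
\end{equation}
and in this case $\phi$ is an edge polynomial. The exponents of $u$ in the $a$-principal part of $F$ can only decrease as $a$ increases, and just above $m$ only the lowest survives. So for $m>1$ the conditions in \eqref{euler} hold exactly when $(\rho,a)$ is degenerate for some $a>m$. Every violation of (N) has this form after exchanging or reflecting the variables. Thus $\theta=\frac12$ if and only if (N) holds.

For the upper bounds, fix an admissible weight $W$, and for a cutoff $\Theta$ write
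\[ T(\Theta):=\lambda\int e^{i\lambda(\Phi+\xi\cdot z)}W(H)\psi\,\Theta\,dz. \]
We use Gabrielov's finiteness theorem \cite[Theorem 3.14]{bm}: for a map which is real analytic near a compact rectangle, the number of components of a fiber in the rectangle is bounded independently of the fiber. Applied to $(H,x)$ and $(H,y)$, it shows that Lemma \ref{roughlem} is available for $H$ and its rescalings. Applied to $\nabla\Phi$, it shows that $\Phi+\xi\cdot z$ has $O(1)$ nondegenerate critical points near the origin.

Given $c_0>0$, we may take $U$ so small that $|\nabla\Phi|\le c_0/2$ on $U$. Lemma \ref{roughlem} then gives $|T(1)|\lesssim1$ for $|\xi|\ge c_0$. \emph{In the upper bounds we may therefore assume that $\xi$ is as small as we please.} The large constants $A$ below, the constant $c_0$, and finally $U$ are chosen depending only on $\Phi$.

For a series $K(x,u)$ and $0<t,w<1$, let $K^*=K^*(t,w)$ be the maximum of $t^jw^k$ over the monomials of $K$. Thus $K^*(t,t^a)=t^{v_a(K)}$, $(K_1K_2)^*=K_1^*K_2^*$, and $(K_1+K_2)^*\le\max\{K_1^*,K_2^*\}$. The series $K$ is a finite sum of its own monomials times convergent series with nonnegative exponents. So on $\Omega=[\frac14,4]\times[-4,4]$, for small $t$ and $w$,
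\begin{equation}\label{size}
K(tx,wu)=O_\infty(K^*).
\end{equation}
Suppose that $cx^ju^k$ is the $a$-principal part of $K$ for all $a\in(a',a'')$, and that $t^{a''}\le w\le t^{a'}$. Applying \eqref{size} to $K-cx^ju^k$ gives
\begin{equation}\label{monomial}
K(tx,wu)=t^jw^k\big(cx^ju^k+O_\infty(e)\big),\qquad e:=\frac w{t^{a'}}+\frac{t^{a''}}w+t^{1/q}.
\end{equation}
Here $q$ is the common denominator of the exponents, and $t^\infty:=0$.

\subsection{Estimates on a Single Rectangle}\label{rectsec}

Fix linear coordinates, a rational $\gamma\ge0$, and a smooth $\Theta$ with compact support in $\{\frac12\le x\le2\}$. For small dyadic $t$, let
\begin{equation}\label{rect}
\Theta_t(x,y):=\Theta(x/t,y/t^\gamma).
\end{equation}
If $\Phi_{yy}\equiv0$, then $\Phi=b_0(x)+b_1(x)y$ and $H=-(b_1')^2$. Integration by parts in $y$ gives
\[ |T(\Theta_t)|\lesssim\int_{t/2}^{2t}\lambda t^\gamma|b_1'|\,(1+\lambda t^\gamma|b_1+\xi_2|)^{-2}dx\lesssim1, \]
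and no further decomposition is made. Suppose from now on that $\Phi_{yy}\not\equiv0$.

By the Weierstrass and Puiseux theorems, for $x>0$ each of $H$ and $\Phi_{yy}$ is the product of a unit, a power of $x$, and finitely many factors $y-r(x)$, where $r$ is a convergent complex Puiseux series with $r(0)=0$. List the distinct roots $r$ of $H\Phi_{yy}$ in some order, together with an auxiliary root $r_0(x):=i\delta_0x^\gamma$, where $\delta_0>0$ is a small constant. Put
\[ d_r:=|y-r(x)|,\qquad\zeta_r:=\prod_{r'}\varphi\Big(\frac{d_r}{2d_{r'}}\Big),\qquad\pi_r:=\zeta_r\prod_{r'\text{ before }r}(1-\zeta_{r'}). \]
Since $\zeta_r=1$ when $d_r$ is minimal, $\sum_r\pi_r=1$ almost everywhere. For dyadic $w$, the \emph{box} $(r,t,w)$ is the support of $\psi\Theta_t\pi_r\eta(d_r/w)$. Only nonempty boxes are considered. Comparison with $d_{r_0}$ shows that $w\lesssim t^\gamma$ and $r=O(x^\gamma)$. When $\gamma=0$, the choice of $\delta_0$ keeps $w$ small.

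Fix $r$, and let $\rho:=\operatorname{Re}r$ and $u:=y-\rho(x)$. On the box we have $|u|\le2w$ and $d_{r'}\gtrsim w$, so
\[ d_{r'}\approx w+|r'(t)-\rho(t)|\approx(y-r')^*\qquad\text{for every }r'. \]
Consequently $|H|\approx H^*$ and $|S|\approx S^*$ on the box. Together with \eqref{size}, this shows that
\[ (H^*)^{-1/2}W(H)\psi\Theta_t\pi_r\eta(d_r/w) \]
is a normalized amplitude in the variables $(x/t,u/w)$.

A shear of $y$ removes any linear term of $\rho$ without affecting $x$, $u$, $H$, $S$, or the smallness of $\xi$. Afterwards $\rho=cx^m+\cdots$ with $c\neq0$ and $0<m\ne1$, or else $\rho=0$ and we put $m=\infty$. Write $F=b_0(x)+b_1(x)u+O(u^2)$. Both $b_0$ and $b_1$ vanish at $0$. The rescaled phase has the form considered in Section \ref{boxsec}, with
\[ h=b_0(tx)+\xi_1tx+\xi_2\rho(tx),\qquad p=w(b_1(tx)+\xi_2),\qquad\kappa=t^2\rho''(tx)/w. \]
By \eqref{identity}, $Q=t^2\cQ$ and $\cD=t^2w^2H$. The hypotheses of Lemma \ref{boxlem} hold with
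\[ B_0=b_0^*,\quad B_1=wb_1^*,\quad B_2=w^2S^*,\quad R=t^m/w,\quad\Delta=t^2w^2H^*, \]
and its left side is the modulus of the contribution of the box to $T(\Theta_t)$.

Only \eqref{third} requires comment. Suppose $b_0=\tilde cx^n+\cdots$ with $\tilde c\neq0$, and let $N:=t^n+|\xi_1|t+|\xi_2|t^m$. Up to an error $o(N)$ in $C^4$ as $t\to0$, the function $h$ equals $\tilde ct^nx^n+\xi_1tx+c\xi_2t^mx^m$, the last term being absent if $\rho=0$. If $n$ equals $1$ or $m$, the coinciding terms do not cancel, because $\xi$ is small. The derivatives of distinct positive powers of $x$ have nonvanishing Wronskian, so $|h'|+|h''|+|h'''|\approx N$, and $h=O_\infty(N)$. Van der Corput's lemma on $O(1)$ subintervals gives \eqref{third}.

Next we bound $\Lambda$, which is zero if $\rho=0$. Otherwise, let $a_*$ be the least $a\ge m$ such that $B_2\le\max\{B_0,B_1\}$ at $w=t^a$, with $a_*=\infty$ if there is none. This number does not depend on $t$. If $m>1$, the horn $(\rho,a)$ is degenerate for $m<a\le a_*$. Put $w_*:=t^{a_*}$. For $w\le w_*$, with $\Sigma:=S^*(t,w)/S^*(t,w_*)\le1$, we have either $B_2/B_1\le\Sigma w/w_*$ or $B_2/B_0\le\Sigma(w/w_*)^2$. Therefore
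\begin{equation}\label{Lambda}
\Lambda\le(t^m/w)^{1/2}\ \text{ always},\qquad\Lambda\le(t^m/w_*)^{1/2}\,\Sigma^{1/3}\ \text{ if }w\le w_*.
\end{equation}
If (N) holds, then $a_*=m$ by \eqref{euler}, and so $\Lambda\le1$.

\begin{proposition}\label{rectprop}
Uniformly in $t$, $\lambda$, and small $\xi$,
\[ |T(\Theta_t)|\lesssim1+\sum_{r,w}\Lambda\,\big(\omega(\lambda B_2)+\omega(\lambda B)\big), \]
where the sum is over the boxes $(r,t,w)$ on which $W(H)\not\equiv0$. If \textup{(N)} holds, then $|T(\Theta_t)|\lesssim1$.
\end{proposition}

\begin{proof}
Fix $r$. Since $B_2$ and $B$ at least double when $w$ doubles, $\sum_w(\omega(\lambda B_2)+\omega(\lambda B))\lesssim1$. So the second assertion follows from the first, and it remains to deal with the first two terms in Lemma \ref{boxlem}.

Let $\mathcal A$ be the finite set consisting of $\gamma$ and those $a>\gamma$ for which the $a$-principal part of $F_u$, of $\cQ$, or of some $y-r'$ has more than one term. There are $O(1)$ boxes with $w$ within a factor $A$ of some $t^a$, $a\in\mathcal A$, and for these we apply Lemma \ref{boxlem} with $\Pi=1$. They include all boxes with $r=r_0$. The other boxes lie in finitely many ranges
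\[ At^{a''}<w<A^{-1}t^{a'}, \]
where $a'<a''$ are consecutive in $\mathcal A\cup\{\infty\}$. In such a range, each $|r'-\rho|$ is either $O(w/A)$ throughout or $\gtrsim Aw$ throughout; call $r'$ \emph{near} or \emph{far} accordingly. The root $r$ is near, so $|u|\approx w$ on the boxes. Each of $H$, $S$, $F_u$, and $\cQ$ (unless $\cQ=0$) has a single principal monomial for $a'<a<a''$, and \eqref{monomial} holds with small $e$. There are three cases.

\emph{Case 1: the principal monomial of $F_u$ contains $u$.} Then $B_2\ge B_1$, and $w|F_u|\approx B_2$ on the box. Since $f_u=w(F_u+\xi_2)$, we may take $\Pi=0$ unless $|\xi_2|\approx B_2/w$. This happens for $O(1)$ values of $w$.

\emph{Case 2: the principal monomial of $H$ contains $u$, and that of $F_u$ does not.} Then $B=B_1$, and each of $H^*$, $\Delta/B_1^2$, and $\lambda\Delta B_2/B_1^2$ at least doubles when $w$ doubles. Each of the $O(1)$ nondegenerate critical points of $\Phi+\xi\cdot z$ satisfies $|H|\approx H^*(t,w)$ for $O(1)$ values of $w$. For all other $w$ we take $\Pi=\omega(\lambda\Delta B_2/B_1^2)$. Both terms then sum to $O(1)$.

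\emph{Case 3: neither principal monomial contains $u$.} Here we merge the boxes instead of using Lemma \ref{boxlem}. Since $r$ is a near root of $HS$, the principal monomial of $S$ contains $u$, and so does that of $\cQ S$ if $\cQ\ne0$. The principal monomial of $P$ is the leading term of $b_1'$. For irrational $a\in(a',a'')$, distinct monomials have distinct weights. So \eqref{identity} forces $v_a(\cQ S)>v_a(P^2)$, as otherwise the principal monomial of $H$ would contain $u$. It follows that $H^*=(P^*)^2$, that is, $\Delta=B_1^2$. It also follows that each of the ratios
\[ \frac{t^2\cQ^*B_2}{B_1^2}=\frac{\cQ^*S^*}{(P^*)^2},\qquad\frac{B_2}{B_1} \]
is zero or a monomial $t^jw^k$ with $k\ge1$ and $j+a'k\ge0$. Both are therefore at most $1/A$. The identity $\rho''S=F_{xxu}-\cQ_u$ gives $RB_2\le\max\{B_1,t^2\cQ^*\}$, so $RB_2^2\le B_1^2/A$ as well. Thus Lemma \ref{saddlelem} applies for every $w$ in the range.

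On the support of $\Theta_t\eta(d_r/w)$ we have $\zeta_{r'}=1$ for near roots and $\zeta_{r'}=0$ for far ones. So $\pi_r$ equals one and the same constant on all these sets. The sum over $w_2\le w\le w_1$ of $\eta(d_r/w)$ is $\varphi(d_r/w_1)-\varphi(2d_r/w_2)$. By \eqref{monomial}, $|H|\approx H^*$ on the whole region $x\approx t$, $|u|\le4w_1$. Hence the two terms give normalized amplitudes at the scales $w_1$ and $w_2$ respectively. By Lemma \ref{saddlelem} the entire range contributes $O(1)$. If it is infinite, we let $w_2\to0$.
\end{proof}

\subsection{Vertex Estimates}\label{vertexsec}

In this subsection and the next, assume (N). The gradient of the lowest homogeneous part $\phi$ of $\Phi$ vanishes, away from the origin, only on the lines given by its repeated real linear factors. For each such line, choose linear coordinates in which it is $y=0$. Let $1=a_0<a_1<\cdots<a_\nu<a_{\nu+1}=\infty$ be such that the vertex $(j_l,k_l)$ is principal for $a_l<a<a_{l+1}$, with $k_0>\cdots>k_\nu$. Note that $k_0\geq2$. The conic cutoff $\varphi(Ay/|x|)$ is the sum of the \emph{vertex cutoffs}
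\[ \Psi_l:=\varphi\Big(\frac{Ay}{|x|^{a_l}}\Big)-\varphi\Big(\frac y{A|x|^{a_{l+1}}}\Big),\qquad0\le l\le\nu, \]
where the second term is omitted for $l=\nu$, and the \emph{edge cutoffs}
\[ \varphi\Big(\frac y{A|x|^{a_l}}\Big)-\varphi\Big(\frac{Ay}{|x|^{a_l}}\Big),\qquad1\le l\le\nu. \]

Consider a vertex $(j,k)=(j_l,k_l)$ with $j,k\ge1$ and monomial $cx^jy^k$. It is not $(1,1)$, because $H(0)=0$. The Hessian determinant of the monomial is $-(c'x^{j-1}y^{k-1})^2$, where $c':=|c|\sqrt{jk(j+k-1)}$. Split $\Psi_l$ into bi-dyadic pieces $\Psi_l\,\eta(x/t)\eta(y/w)$, with $t\le t_0$ for a small constant $t_0$. Put
\[ M:=t^jw^k,\qquad D:=t|\xi_1|+w|\xi_2|. \]
By \eqref{monomial} in each quadrant, the rescaled phase is $M(cx^jy^k+O_\infty(e))+t\xi_1x+w\xi_2y$ with small $e$, and $tw|H|^{1/2}\approx M$. Stationary phase shows that every piece contributes $O(1)$ to $T(\Psi_l)$.

Call a piece \emph{stationary} if $t|\xi_1|\approx M\approx w|\xi_2|$. There are $O(1)$ of these, since $(j-1,k)$ and $(j,k-1)$ are linearly independent. On the others the rescaled gradient has size $M+D$, so the contribution is
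\begin{equation}\label{nonstat}
O\big(\lambda M(1+\lambda(M+D))^{-2}\big).
\end{equation}

Suppose first that $W=\epsilon^{1/2}\chi(\cdot/\epsilon)$. Only pieces with $t^{j-1}w^{k-1}\approx\epsilon^{1/2}$ matter. If $j\ne k$, then $M$ takes each dyadic size $O(1)$ times among them, and \eqref{nonstat} gives $|T(\Psi_l)|\lesssim1$. If $j=k$, there are $O(\log\frac1\epsilon)$ pieces, so $|T(\Psi_l)|\lesssim\log\frac1\epsilon$.

Suppose next that $W=|\cdot|^{1/2}$ and that $j$ or $k$ is odd. We claim that $|T(\Psi_l)|\lesssim1$. Among the pieces with a given dyadic size of $M$, the numbers $t$ and $w$ vary geometrically in opposite directions. Hence $\sum(e+\omega(D/M))\lesssim1$ over these pieces, and so
\begin{equation}\label{errors}
\sum_{t,w}\omega(\lambda M)\big(e+\omega(D/M)\big)\lesssim1.
\end{equation}
Fix a small $c_1>0$. When $D\ge c_1M$, the bound \eqref{nonstat} is $O(\omega(\lambda M)\omega(D/M))$. When $D<c_1M$, replace the phase by $cx^jy^k$, the weight by $c'|x|^{j-1}|y|^{k-1}$, and $\psi$ by $\psi(0)$. This changes the contribution by $O(\lambda M(1+\lambda M)^{-2}(e+D/M))$. To see this, interpolate linearly between the two phases and between the two amplitudes, differentiate in the interpolation parameter, and integrate by parts; all the rescaled phases have gradient of size $M$. By \eqref{errors},
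\[ T(\Psi_l)=O(1)+c'\psi(0)\,\lambda\int e^{i\lambda cx^jy^k}|x|^{j-1}|y|^{k-1}\Psi\,dx\,dy, \]
where $\Psi$ is the sum of the pieces with $D<c_1M$. The function $\Psi$ is even in each variable, and $x^jy^k$ is odd in one of them. So the last term is a constant multiple of
\[ \lambda\int_0^\infty\cos(\lambda c\tau)N(\tau)\,d\tau,\qquad N(\tau):=\int_0^\infty\Psi\big(x,(\tau/x^j)^{1/k}\big)\frac{dx}x. \]
The derivatives of $\Psi$ in $(\log x,\log y)$ are bounded. On the curve $x^jy^k=\tau$ they vanish unless one of
\[ x/t_0,\quad y/x^{a_l},\quad x^{a_{l+1}}/y,\quad x|\xi_1|/\tau,\quad y|\xi_2|/\tau \]
is comparable to one, and this occurs on a set of bounded measure for $dx/x$. Thus $|\tau N'|+|\tau^2N''|\lesssim1$. Also, $N$ vanishes for large $\tau$, and so grows at most logarithmically at $0$. Integration by parts turns the expression into $-c^{-1}\int_0^\infty\sin(\lambda c\tau)N'(\tau)\,d\tau$, with no boundary term. The part with $\tau<1/\lambda$ is $O(1)$ because $|\sin(\lambda c\tau)|\lesssim\lambda\tau$. The rest is $O(1)$ by one more integration by parts. This proves the claim.

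\subsection{Edge Estimates}

After the vertex cutoffs with $j_l,k_l\ge1$ are subtracted from $1$, the following cutoffs remain.
\begin{itemize}
\item The edge cutoffs. For these take $\gamma=a_l$.
\item The cutoffs $\Psi_\nu$ with $k_\nu=0$. For these take $\gamma=a_\nu$.
\item One minus the sum of the conic cutoffs, when $\phi$ is not a multiple of a power of a linear form. Split it smoothly into cones $|y|\lesssim|x|$ and $|x|\lesssim|y|$, exchange the variables in the latter, and take $\gamma=1$.
\item When $\phi=cy^d$, there is just one line, and $j_0=0$. We combine the complement of the conic cutoff with $\Psi_0$ to get $1-\varphi(y/(A|x|^{a_1}))$, or $1$ if $a_1=\infty$. Exchange the variables and take $\gamma=1/a_1$.
\end{itemize}
On $U$, a dyadic decomposition in $x$ and a reflection write each of these as a sum of cutoffs $\Theta_t$ of the form \eqref{rect}. Put $M:=t^n$, where $n$ is the least value of $j+\gamma k$ among the monomials of $\Phi$. In every case $n>\max\{1,\gamma\}$. Moreover $M^{-1}\Phi(tx,t^\gamma y)$ is $O_\infty(1)$, and its gradient is bounded below on the support of the rescaled amplitude. This follows from (N) in the first case and from the choice of the lines in the third. In the other two cases it holds because $A$ is large, so that a pure power of $x$ dominates.

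The relation $t|\xi_1|+t^\gamma|\xi_2|\approx M$ holds for $O(1)$ values of $t$, and for these Proposition \ref{rectprop} gives $|T(\Theta_t)|\lesssim1$. For every other $t$, the rescaled phase has gradient of size $M':=M+t|\xi_1|+t^\gamma|\xi_2|$. Apply Lemma \ref{roughlem} with frequency $\lambda M'$, with $K=t^{2+2\gamma}M^{-2}H(tx,t^\gamma y)$, and with the correspondingly rescaled weight. We obtain
\[ |T(\Theta_t)|\lesssim\lambda M(1+\lambda M)^{-3/2}, \]
which sums over $t$ to $O(1)$.

Together with Section \ref{vertexsec}, this proves \eqref{mainest} when $\theta=\frac12$. It also proves \eqref{damped} for $\sigma=\theta=\frac12$ outside the exceptional case.

\subsection{Horn Estimates}\label{hornsec}

Now suppose $\theta>\frac12$. Split the plane smoothly into the cones $|y|\lesssim\pm x$ and $|x|\lesssim\pm y$, and use Section \ref{rectsec} with $\gamma=1$ in each. This produces finitely many curves $\rho$, all with $m>1$. Those with $\rho=0$ have $\Lambda=0$ and are ignored in the sums below. Let $\vartheta$ be any positive number such that
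\begin{equation}\label{vartheta}
a-m\le2\vartheta\,v_a(H)\qquad\text{for these curves and all finite }a\in(m,a_*].
\end{equation}
By \eqref{value}, $\vartheta=\theta-\frac12$ is one such number. Take $W=\epsilon^{1/2}\chi(\cdot/\epsilon)$. Since $|H|\lesssim t$ on the support of $\Theta_t$, only $t\gtrsim\epsilon$ contribute. With $Z:=(H^*)^\vartheta\Lambda$, Proposition \ref{rectprop} gives
\begin{equation}\label{refined}
\lambda|I_\epsilon(\lambda,\xi)|\lesssim\epsilon^{-\frac12}\log\frac1\epsilon+\epsilon^{-\frac12-\vartheta}\sum_{H^*\approx\epsilon}Z\,\big(\omega(\lambda B_2)+\omega(\lambda B)\big),
\end{equation}
where the sum is over boxes. We claim that, uniformly in $\mu>0$,
\begin{equation}\label{count}
\sum_{N\approx\mu}Z^{1/2}\lesssim1\qquad\text{for each }N\in\{H^*,B_2,B\}.
\end{equation}

If $w>w_*$, then $Z\le Z':=(H^*)^\vartheta(t^m/w)^{1/2}$, and $Z'\le1$. This is trivial for $w\ge t^m$, and it is \eqref{vartheta} for $w=t^a<t^m$. If $w\le w_*$, put $\delta:=\min\{\vartheta,\frac13\}$. By \eqref{Lambda} and the same inequality at $w_*$,
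\[ Z\le\Big(\frac{H^*(t,w)}{H^*(t,w_*)}\Big)^\vartheta\Sigma^{1/3}\le\Big(\frac{(HS)^*(t,w)}{(HS)^*(t,w_*)}\Big)^\delta\lesssim Z':=\Big(\frac w{w_*}\Big)^\delta. \]
The last step holds because $HS$ has the factor $y-r$, for which $(y-r)^*(t,w)\approx w$.

The boxes fall into finitely many classes, on each of which $Z'=t^{e_1}w^{e_2}\le1$ and $N=t^jw^k$, with $j,k\ge0$ not both zero. If $(e_1,e_2)$ and $(j,k)$ are linearly independent, then $Z'$ takes each dyadic size $O(1)$ times when $N\approx\mu$, and \eqref{count} follows. If they are dependent, $e_1$ and $e_2$ cannot have opposite signs, so $w>w_*$. Writing $H^*=t^{j'}w^{k'}$, we then have $e_1=\vartheta j'+\frac m2>0$ and $e_2=\vartheta k'-\frac12$. The value $k=0$ is impossible, since it would force $N=H^*$ and hence $e_2=-\frac12\ne0$. Thus $e_1,e_2>0$, and $\sum(Z')^{1/2}$ converges over all dyadic $t,w<1$. This proves \eqref{count}.

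Take $\vartheta=\theta-\frac12$. Then \eqref{refined} and \eqref{count} with $N=H^*$ give \eqref{mainest}. To obtain \eqref{damped}, write $|\tau|^\sigma=\sum_\epsilon\epsilon^\sigma\chi(\tau/\epsilon)$, with $\epsilon$ dyadic and $\chi(\tau)=|\tau|^\sigma\eta(\tau)$. For $\sigma>\theta$ we simply sum \eqref{mainest}, whether or not $\theta=\frac12$. For $\sigma=\theta>\frac12$ we sum \eqref{refined}. Each box occurs for $O(1)$ values of $\epsilon$, and the sum of $Z(\omega(\lambda B_2)+\omega(\lambda B))$ over all boxes is $O(1)$ by \eqref{count} with $N=B_2$ and $N=B$. All the upper bounds are now proved.

\subsection{Lower Bounds}\label{lowersec}

Let $\chi$ and $\psi$ be as in the second assertion of Theorem \ref{main}. By Fourier inversion, multiplying the amplitude by a function $b$ increases a supremum over $\xi$ by at most a factor $C\|\widehat b\|_1$. This norm is invariant under affine changes of variable. We may therefore insert a fixed bump function adapted to any rectangle.

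\emph{Nondegenerate points.} For small $\epsilon$, the intermediate value theorem gives a point $z$ with $\psi(z)\gtrsim1$ and $\chi(H(z)/\epsilon)\gtrsim1$. Localize to a sufficiently small neighborhood of $z$, take $\xi=-\nabla\Phi(z)$, and let $\lambda\to\infty$. Stationary phase shows that the left side of \eqref{mainest} is $\gtrsim\epsilon^{-1/2}$, and that \eqref{damped} requires $\sigma\ge\frac12$.

\emph{Vertices.} Let $cx^jy^k$, with $j,k\ge1$, be the $a$-principal part of $\Phi$ in some linear coordinates. Put $x=tX$, $y=t^aY$, $M=t^{j+ak}$, and $L=t^{-\beta}$. There is $\delta>0$ such that, for every sufficiently small $\beta>0$ and for $|X|,|Y|\le2L$,
\[ \frac\Phi M=cX^jY^k+O(t^\delta),\qquad\frac{t^{2+2a}H}{M^2}=-(c'X^{j-1}Y^{k-1})^2+O(t^\delta), \]
and $\psi=\psi(0)+O(t^\delta)$. Insert $\varphi(X/L)\varphi(Y/L)$ and take $\xi=0$.

If $j=k$, then $k\geq2$, and we choose $t$ so that $\epsilon=M^2t^{-2-2a}$. Then $|XY|\approx1$ on the support of $\chi(H/\epsilon)$, and $\chi(H/\epsilon)\gtrsim1$ when $XY$ lies in a certain fixed interval. If $\lambda$ is a small multiple of $1/M$, the real part of $e^{i\lambda\Phi}$ is at least $\frac12$ on the support. So the left side of \eqref{mainest} is $\gtrsim M^{-1}t^{1+a}\log L\approx\epsilon^{-1/2}\log\frac1\epsilon$.

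If $j$ and $k$ are even, take $\sigma=\frac12$ and $\lambda=1/M$. For small $\beta$, the product of $\lambda$ and the localized integral in \eqref{damped} equals
\[ c'\psi(0)\int e^{icX^jY^k}|X|^{j-1}|Y|^{k-1}\varphi(X/L)\varphi(Y/L)\,dX\,dY+o(1) \]
as $t\to0$. With $\tau_1=(X/L)^j$ and $\tau_2=L^jY^k$, the integral becomes
\[ \frac4{jk}\int_0^\infty\varphi\big((\tau_2/L^{j+k})^{1/k}\big)\int_0^\infty e^{ic\tau_1\tau_2}\varphi(\tau_1^{1/j})\,d\tau_1\,d\tau_2. \]
The inner integral is bounded and equals $i/(c\tau_2)+O(\tau_2^{-2})$. The expression thus has size $\log L\to\infty$, and \eqref{damped} fails for $\sigma=\frac12$.

\emph{Horns.} Fix a degenerate horn, and let $\theta':=(v_a(\Phi)-1-a)/v_a(H)$. By \eqref{value}, $\theta$ is the supremum of these numbers. Let $H_a$ be the $a$-principal part of $H$. Choose $u_0$ with $H_a(1,u_0)\ne0$, and $\tau_0$ of the same sign as $H_a(1,u_0)$ with $\chi(\tau_0)>0$. Define $t$ by $t^{v_a(H)}H_a(1,u_0)=\tau_0\epsilon$. Consider the set where $(x/t,u/t^a)$ lies in a small fixed neighborhood of $(1,u_0)$. It has measure $\approx t^{1+a}$, and on it $\chi(H/\epsilon)\psi\gtrsim1$ and $|\Phi|\le\delta:=Ct^{v_a(\Phi)}$. The Fej\'er kernel $\int_{|\lambda|\le1/\delta}(1-\delta|\lambda|)e^{i\lambda\Phi}d\lambda$ is nonnegative, and is $\gtrsim1/\delta$ when $|\Phi|\le\delta$. Hence, for some $C_1$,
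\begin{equation}\label{knapp}
\int_0^{\epsilon^{-C_1}}|I_\epsilon(\lambda,0)|\,d\lambda\gtrsim\delta^{-1}t^{1+a}\approx\epsilon^{-\theta'}.
\end{equation}
The same argument for the integral in \eqref{damped} gives the lower bound $\epsilon^{\sigma-\theta'}$. So \eqref{damped} implies $\epsilon^{\sigma-\theta'}\lesssim\log\frac1\epsilon$, and therefore $\sigma\ge\theta'$. This completes the proof of Theorem \ref{second}.

Suppose finally that $\theta>\frac12$. Any $\vartheta>0$ satisfying \eqref{vartheta} gives $\lambda|I_\epsilon|\lesssim\epsilon^{-1/2-\vartheta}$, so \eqref{knapp} forces $\frac12+\vartheta\ge\theta$. Consequently the supremum \eqref{theta} may be restricted to the finitely many curves of Section \ref{hornsec}, with $m<a\le a_*$. On each curve, $(a-m)/v_a(H)$ is continuous and piecewise fractional linear in $a$, with rational coefficients and finitely many rational break points. Thus $\theta$ is rational, and it is attained either by a horn or in a limit $a\to a_*=\infty$.

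In the second case $F=b(x)u^k+O(u^{k+1})$ with $k\ge2$ and $b\not\equiv0$, and \eqref{value} gives $\theta=(k-1)/(2k-3)$. By \eqref{identity},
\[ H=-k^2(k-1)\rho''b^2u^{2k-3}+O(u^{2k-2}) \]
for $x$ in a small fixed interval on which $\rho''b\ne0$ and $\psi(x,\rho(x))>0$. With $w:=\epsilon^{1/(2k-3)}$, there is therefore a set of measure $\approx w$ on which $\chi(H/\epsilon)\psi\gtrsim1$ and $|\Phi|\lesssim w^k$. So in both cases \eqref{knapp} holds with $\theta'=\theta$.

It remains to deduce the lower bound from \eqref{knapp} without losing a logarithm. Take square roots in \eqref{refined} with $\vartheta=\theta-\frac12$, and use \eqref{count} together with $\int_0^\infty\omega(\tau)^{1/2}d\tau/\tau<\infty$. This gives
\[ \int_1^{\epsilon^{-C_1}}\big(\lambda|I_\epsilon(\lambda,0)|\big)^{1/2}\frac{d\lambda}\lambda\lesssim\epsilon^{-1/4}\log^{3/2}\frac1\epsilon+\epsilon^{-\theta/2}\lesssim\epsilon^{-\theta/2}. \]
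Combining this with \eqref{knapp}, we find
\[ \epsilon^{-\theta}\lesssim1+\epsilon^{-\theta/2}\sup_{\lambda>0}\big(\lambda|I_\epsilon(\lambda,0)|\big)^{1/2}. \]
Hence $\sup_\lambda\lambda|I_\epsilon(\lambda,0)|\gtrsim\epsilon^{-\theta}$ for small $\epsilon$, which completes the proof of Theorem \ref{main}.\qed

\end{document}
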